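\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage[all]{xy}
\usepackage[colorlinks, linkcolor=blue, citecolor=blue]{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\Sph{\mathbb{S}}
\newcommand\RP{\mathbb{R}P}
\newcommand\del{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\mcal}{\mathcal}
\newcommand{\xra}{\xrightarrow}
\newcommand{\an}[1]{\langle #1 \rangle}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Iv}{Iv}
\DeclareMathOperator{\Thom}{Th}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
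\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Extended quadratic forms in the metastable range]{Extended quadratic forms and the classification of manifolds in the metastable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wall classified almost closed $(q{-}1)$-connected $2q$-manifolds by extended quadratic forms over $\Z$. We define extended quadratic forms on a finite complex $K$ of dimension $k \geq 3$, with any fundamental group, and prove that they classify the smooth $n$-dimensional thickenings of $K$ when $2n \geq 3k+3$. In particular, they classify almost closed $r$-connected $n$-manifolds for all $n \leq 3r$.

When $3r \geq n + 2\log_2 n + 12$ we prove that these forms split. The manifolds then correspond bijectively to finite $r$-connected spectra $Y$ with a nonsingular class in $\pi_n(D_2Y)$ and an arbitrary class in $KO_n(Y)$. It follows that, for every fixed value of $n-2r$, their classification is eventually periodic in $r$.
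\end{abstract}

\maketitle

\section{Introduction} \label{s:intro}

A compact smooth manifold is {\em almost closed} if its boundary is a homotopy sphere. For $q \geq 3$, Wall \cite{Wa1} showed that almost closed $(q{-}1)$-connected $2q$-manifolds correspond bijectively to nonsingular extended quadratic forms over the form parameter $\pi_{q-1}\{SO_q\}$. The bilinear part of such a form counts intersections, and its refinement records the normal bundles of embedded spheres. Crowley and Nagy \cite{C-N} have worked out the algebra of extended quadratic forms over $\Z$, showing among other things that every form parameter is the sum of an indecomposable one and an abelian group. For large $q$, Wall's form parameter splits as $Q_\pm \oplus \pi_q(BO)$ in their notation, so that a manifold amounts to an ordinary quadratic form and an unrelated stable vector bundle.

Forms over $\Z$ see only the middle dimension. One expects quadratic data to suffice in the much larger {\em metastable range}, in which the connectivity is at least about a third of the dimension. The classification problem in this range is the motivation for the work of Burklund, Hahn and Senger on inertia groups \cite{B-H-S2}. In this paper we extend Wall's theorem to the metastable range, and we extend the splitting to the same range up to a logarithmic term.

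\subsection{Extended quadratic forms on a complex} \label{ss:intro-forms}

Let $K$ be a finite complex and $\tau$ a vector bundle of rank $n$ over $K$. For $x, y \in K$, pull $\tau$ back to the space of paths from $x$ to $y$ by evaluating at the midpoint, and let $E_\tau(x,y)$ be the Thom space of the result. These spaces are the fibres of a fibration
\[ E_\tau \to K \times K. \]
The group $\Z_2$ acts on $K \times K$ by exchanging the factors, and on $E_\tau$ by reversing paths and negating vectors. The base points form a section $\infty$. Over the diagonal $\Delta$ there is a second section $z$, given by constant paths and zero vectors.

An {\em $n$-dimensional extended quadratic form on $K$}, or simply a {\em form}, is a pair $\mu = (\tau, \lambda)$, where $\tau$ has rank $n$ and $\lambda$ is an equivariant section of $E_\tau$ which extends $z$. We write $Q^n(K)$ for the set of homotopy classes of forms. An $n$-manifold $N$ carries a form $\mu_N = (TN, \lambda_N)$, in which $\lambda_N$ is the Pontryagin--Thom collapse onto a tubular neighbourhood of the diagonal.

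An {\em $n$-thickening} of a connected complex $K$ is a compact $n$-manifold $N$, with connected boundary and $\pi_1(\del N) \to \pi_1(N)$ an isomorphism, together with a simple homotopy equivalence $\phi \colon K \to N$. Let $\mcal T^n(K)$ be the set of $n$-thickenings, up to diffeomorphisms which commute with the maps from $K$ up to homotopy.

\begin{theorem} \label{t:thick}
Let $K$ be a connected finite complex of dimension at most $k$, where $k \geq 3$. If $2n \geq 3k+3$, then the map
\[ \mcal T^n(K) \to Q^n(K), \quad (N, \phi) \mapsto \phi^*\mu_N, \]
is a bijection. The same holds for oriented thickenings and forms with $\tau$ oriented.
\end{theorem}

\noindent
There is no hypothesis on the fundamental group. The inequality cannot be weakened to $2n \geq 3k+2$; see Remark~\ref{r:sharp}.

\subsection{Highly connected manifolds} \label{ss:intro-hc}

Let $\mcal M^n_r$ be the monoid, under boundary connected sum, of oriented diffeomorphism classes of oriented almost closed $r$-connected $n$-manifolds. We always assume that $n \geq 2r+2$, since otherwise these manifolds are contractible.

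For highly connected complexes the definition of a form simplifies. Let $r \geq 1$, let $B$ be the $r$-connected cover of $BSO(n)$, and let $\Thom(B)$ be the Thom space of its canonical bundle. We let $\Z_2$ act on $\Thom(B)$ by negation and regard $B$ as the zero section. Define
\[ Q^n_r(K) := \bigl[ (K \times K, \Delta), (\Thom(B), B) \bigr]^{\Z_2}, \]
the set of equivariant homotopy classes of maps of pairs. An element $\lambda$ pulls the Thom class back to $H^n(K \times K)$. We call $\lambda$ {\em nonsingular} if the slant product with this class is an isomorphism $H_i(K) \to H^{n-i}(K)$ for $0 < i < n$.

\begin{theorem} \label{t:hc}
Suppose that $n \leq 3r$. Then $\mcal M^n_r$ is in bijection with the set of pairs $(K, \lambda)$, taken up to homotopy equivalence, where $K$ is a finite $r$-connected complex of dimension at most $n-r-1$ and $\lambda \in Q^n_r(K)$ is nonsingular.
\end{theorem}

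\noindent
For $(n,r) = (2q, q{-}1)$ the hypothesis is $q \geq 3$, which is exactly Wall's.

\subsection{Split forms and periodicity} \label{ss:intro-split}

For a spectrum $Y$, let $DY$ be its Spanier--Whitehead dual, let $D_2Y := (Y \wedge Y)_{h\Z_2}$, and let $\tr \colon D_2Y \to Y \wedge Y$ be the transfer. An {\em $(n,r)$-triple} $(Y, \psi, \xi)$ consists of a finite $r$-connected spectrum $Y$ and classes
\[ \psi \in \pi_n(D_2Y) \qquad \text{and} \qquad \xi \in KO_n(Y), \]
such that the map $\Sigma^nDY \to Y$ adjoint to $\tr(\psi)$ is an equivalence. An isomorphism of triples is an equivalence of spectra which preserves both classes, and triples are added by taking wedge sums.

\begin{theorem} \label{t:split}
Suppose that
\begin{equation} \label{eq:range}
3r \geq n + 2\log_2 n + 12.
\end{equation}

a) For finite $r$-connected complexes $K$ of dimension at most $n-r-1$, there is a natural bijection
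\[ Q^n_r(K) \cong \pi_n(D_2K^*) \times \wt{KO}(K), \qquad \text{where } K^* := \Sigma^nD\Sigma^\infty K. \]

b) The monoid $\mcal M^n_r$ is isomorphic to the monoid of isomorphism classes of $(n,r)$-triples. The triple of a manifold $N$ has $Y = N^* \simeq \Sigma^\infty N$, and $\xi$ is dual to the stable tangent bundle of $N$.
\end{theorem}

\noindent
In particular, no relation is imposed between $\psi$ and $\xi$: every stable vector bundle over $N$ is the stable tangent bundle of an almost closed manifold homotopy equivalent to $N$. Some strengthening of $n \leq 3r$ is necessary in Theorem~\ref{t:split}, since a triple has an even intersection form and the punctured Cayley plane does not.

Wall's answer depends, for large $q$, only on $q$ mod $8$. Our next result shows that this is the first case of a general periodicity. Let $\varphi(m)$ be the number of integers $0 < i \leq m$ with $i \equiv 0, 1, 2$ or $4$ mod $8$.

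\begin{theorem} \label{t:period}
Suppose that \eqref{eq:range} holds, and let $d$ be a positive multiple of both $8$ and $2^{\varphi(n-2r-1)}$. Then there is an isomorphism of monoids
\[ \mcal M^n_r \cong \mcal M^{n+2d}_{r+d}, \]
which sends $N$ to a manifold homotopy equivalent to $\Sigma^dN$.
\end{theorem}

\subsection{Closed manifolds} \label{ss:intro-closed}

Removing an open disc from a closed oriented $r$-connected $n$-manifold gives an element of $\mcal M^n_r$, and this element determines the manifold up to the action of the group $\Theta_n$ of homotopy spheres. So Theorems~\ref{t:hc} and~\ref{t:split} give complete invariants up to this action. Combining them with the main theorem of \cite{B-H-S2} we obtain the following

\begin{corollary} \label{c:closed}
Fix $c > 5/12$, let $n$ be sufficiently large, and let $cn \leq r \leq n/2 - 1$.

a) If $n$ is odd, then closed oriented $r$-connected $n$-manifolds, up to connected sum with homotopy spheres, are in bijection with isomorphism classes of $(n,r)$-triples.

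b) If $n$ is even, then the number of closed oriented $r$-connected $n$-manifolds with a given triple is either $0$ or $|\Theta_n|$.
\end{corollary}

\noindent
We do not determine the inertia groups in a), or which alternative occurs in b).

\subsection{Earlier work} \label{ss:earlier}

\subsubsection*{Classifications near the middle dimension}
The case $n = 2r+2$ is treated in \cite{Wa1}. The case $n = 2r+3$ is due to Wall \cite{Wa3}, with dimensions $7$ and $15$ completed by Crowley \cite{Cro}. Ishimoto \cite{I} studied $n = 2r+4$ for manifolds with torsion-free homology. In the metastable range, Stolz \cite{Sto} studied the bordism groups of almost closed manifolds, and Burklund, Hahn and Senger \cite{B-H-S1, B-H-S2} studied boundaries and inertia groups. Kreck's modified surgery \cite{Kr}, and its refinement using $Q$-forms by Nagy \cite{N1, N2}, do not require high connectivity, but they take the normal type up to the middle dimension and a bordism class over it as input.

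\subsubsection*{Thickenings}
Wall \cite{Wa2} classified thickenings for $n \geq 2k+1$, and under connectivity hypotheses related $\mcal T^n(K)$ to $\mcal T^{n+1}(K)$ by an exact sequence. Our proof that every form is realised follows his plan of lowering the dimension one step at a time. Metastable classifications of thickenings embedded in a sphere were given by Connolly and Williams \cite{C-W} in codimension zero, and by Farber \cite{F} in codimension one. Klein \cite{Kl} studied the diagonals of highly connected Poincar\'e complexes. The injectivity in Theorem~\ref{t:thick} is a short deduction from the metastable embedding theory of Haefliger \cite{H} and Dax \cite{D}, in the form provided by embedding calculus. In that deduction we pass from a complement to its fibrewise suspension, as Klein and Williams do in \cite{K-W}.

\subsubsection*{The splitting}
When $K$ is a sphere, Theorem~\ref{t:split}~a) is a version, in a slightly smaller range, of the Barratt--Mahowald splitting of $\pi_*(O(m))$ \cite{B-M}. Our proof constructs an equivariant Thom class whose Euler class is constant. This is modelled on Browder's construction of a quadratic refinement from a vanishing Wu class \cite{Br}, and uses equivariant methods as in Crabb \cite{Cra}. The idea of deducing high Adams filtration from Stong's calculations comes from \cite{Sto, B-H-S1}, and we apply Adams' vanishing line in the manner of Mathew \cite{M}.

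\subsection*{Organisation}
Section~\ref{s:prelims} fixes conventions and defines the form of a manifold. Theorem~\ref{t:thick} is proved in Section~\ref{s:thick}, and Theorem~\ref{t:hc} in Section~\ref{s:hc}. In Section~\ref{s:split} we construct the Thom class and prove Theorem~\ref{t:split}. Section~\ref{s:app} contains the proofs of Theorem~\ref{t:period} and Corollary~\ref{c:closed}.

\section{Preliminaries} \label{s:prelims}

In this section we recall the facts about thickenings that we need, and describe the form of a manifold in terms of its configuration space.

\subsection{Conventions} \label{ss:conv}

All manifolds are smooth. A map is {\em $c$-connected} if its homotopy fibres are $(c{-}1)$-connected. We write $\Map$ for mapping spaces and $\map$ for mapping spectra. Constructions are understood homotopy invariantly. Thus maps are replaced by fibrations before taking spaces of lifts, and pushouts are homotopy pushouts.

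``Equivariant'' refers to $\Z_2$ and is meant in the Borel sense. The spaces of equivariant maps that we use are spaces of extensions from $X_0$ to $X$, where $X$ is obtained from $X_0$ by attaching free cells. For these the strict and Borel notions agree. If $K$ has dimension at most $k$, which we may take to mean that it is a simplicial complex of such a dimension, then $K \times K$ is obtained from $\Delta$ by attaching free cells of dimension at most $2k$. Induction over these cells proves the following

\begin{lemma} \label{l:conn}
Let $K$ have dimension at most $k$, and let $E \to E'$ be a $c$-connected equivariant map over $K \times K$. Fix an equivariant section of $E$ over $\Delta$. The map from the space of its equivariant extensions over $K \times K$ to the corresponding space for $E'$ is $(c-2k)$-connected. \qed
\end{lemma}

\subsection{Thickenings} \label{ss:thick}

Let $K$ be a connected finite complex of dimension at most $k$, where $3 \leq k \leq n-3$. We use three results of Wall.

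\begin{enumerate}
\item[(T1)] Every $n$-thickening $N$ of $K$ has a handle decomposition with handles of index at most $k$. (By duality $(N, \del N)$ is $(n{-}k{-}1)$-connected, and \cite[Theorem 3]{Wa4} applies.)
\item[(T2)] If $M$ is an $n$-manifold, then every $(2k{-}n{+}1)$-connected map $K \to M$ is homotopic to a composition $K \xra{\phi} N \subset M$, where $(N,\phi)$ is an $n$-thickening \cite[Embedding Theorem]{Wa2}.
\item[(T3)] If $n \geq 2k+1$, then every rank $n$ vector bundle over $K$ is isomorphic to $\phi^*TN$ for some $n$-thickening $(N, \phi)$ \cite[\S 5]{Wa2}.
\end{enumerate}

\subsection{Forms and their morphisms} \label{ss:forms}

\begin{definition}
The {\em space of forms} $\mcal Q^n(K)$ is the total space of the fibration over $\Map(K, BO(n))$ whose fibre over $\tau$ is the space of equivariant sections of $E_\tau$ extending $z$. Thus $Q^n(K) = \pi_0\mcal Q^n(K)$.
\end{definition}

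A homotopy equivalence $\phi \colon K \to K'$ induces an equivalence $\phi^* \colon \mcal Q^n(K') \to \mcal Q^n(K)$. By a {\em bundle map} $f \colon \tau \to \tau'$ we mean a fibrewise isomorphism, covering a map $K \to K'$ which we also call $f$. It induces $f_* \colon E_\tau \to (f \times f)^*E_{\tau'}$.

\begin{definition}
A {\em morphism} from $\mu = (\tau, \lambda)$ to $\mu' = (\tau', \lambda')$ is a bundle map $f \colon \tau \to \tau'$ together with a path from $(f \times f)^*\lambda'$ to $f_*\lambda$, through equivariant sections of $(f \times f)^*E_{\tau'}$ and relative to $\Delta$. The space of morphisms is denoted $\Mor(\mu, \mu')$.
\end{definition}

\subsection{The form of a manifold} \label{ss:mfd}

Let $N$ be an $n$-manifold, which we replace by its interior in this subsection. Choose a tubular neighbourhood $\theta \colon TN \to N \times N$ of the diagonal of the form $\theta(v) = (\epsilon(v), \epsilon(-v))$, where $\epsilon$ is a rescaled exponential map. We define $\lambda_N(\theta(v))$ to be the vector $v$ over the path $t \mapsto \epsilon(-tv)$, $t \in [-1,1]$, and we set $\lambda_N = \infty$ outside the image of $\theta$. Up to homotopy, $\mu_N = (TN, \lambda_N)$ is independent of the choices.

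Let $C_N$ be the spherical blow-up of the diagonal in $N \times N$. Its interior is $N \times N \setminus \Delta$ and its boundary is the sphere bundle $S(TN)$. The free path space of $N$ is equivariantly equivalent to $N$, so we have
\[ N \times N \simeq C_N \cup_{S(TN)} D(TN) \qquad \text{and} \qquad E_{TN} \simeq (N \times N) \cup_{S(TN)} D(TN), \]
where $D(TN)$ is the disc bundle. In these terms $\lambda_N$ is induced by the projection $C_N \to N \times N$. Hence there is an equivariant pushout square of spaces over $N \times N$,
\begin{equation} \label{eq:push}
\vcenter{\xymatrix{
C_N \ar[r] \ar[d] & N \times N \ar[d]^{\lambda_N} \\
N \times N \ar[r]^-{\infty} & E_{TN}.
}}
\end{equation}
Let $\wh C_N \to N \times N$ be the fibration whose fibre over $(x,y)$ is the space of paths in $E_{TN}(x,y)$ from $\lambda_N(x,y)$ to $\infty$.

\begin{lemma} \label{l:freud}
The map $C_N \to \wh C_N$ defined by \eqref{eq:push} is $(2n-3)$-connected.
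\end{lemma}

\begin{proof}
A homotopy fibre of $C_N \to N \times N$ is $(n{-}2)$-connected, and by \eqref{eq:push} the corresponding fibre of $E_{TN}$ is its unreduced suspension. Apply the Freudenthal theorem.
\end{proof}

\section{The classification of thickenings} \label{s:thick}

In this section we prove Theorem~\ref{t:thick}. We first show that morphisms of forms are realised by embeddings. This gives injectivity, and it also supplies the geometric step in a downward induction on $n$ which gives surjectivity.

\subsection{Embeddings and morphisms} \label{ss:emb}

For $n$-manifolds $N$ and $N'$, let $\Emb(N,N')$ be the space of embeddings of their interiors. Let $\Iv(N,N')$ be the space of pairs consisting of a bundle map $f \colon TN \to TN'$ and an equivariant lift of
\[ C_N \to N \times N \xra{f \times f} N' \times N' \]
to $C_{N'}$, extending the map $S(TN) \to S(TN')$ induced by $f$. An embedding induces a map of blow-ups, and so a point of $\Iv(N,N')$.

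\begin{theorem}[Haefliger, Dax, Goodwillie--Klein--Weiss] \label{t:GKW}
Suppose that $N$ is compact, not necessarily connected, and has a handle decomposition with handles of index at most $k \leq n-3$. Then $\Emb(N,N') \to \Iv(N,N')$ is $(2n-3k-3)$-connected.
\end{theorem}

\noindent
This is the estimate for the second Taylor approximation in \cite[Example 2.2 and Theorem 2.3]{G-W}, which rests on \cite{G-K}. To see that $\Iv(-,N')$ is this approximation, note that it is a good cofunctor on open subsets of $N$. It is polynomial of degree at most $2$, because a pair of points misses one of any three disjoint closed sets. It agrees with $\Emb(-,N')$ on unions of at most two open discs, where both record a frame for each disc and a configuration. So \cite[Theorem 5.1]{We} applies; see also \cite{G-K-W}.

\begin{proposition} \label{p:emb}
Under the same hypotheses there is a $(2n-3k-3)$-connected map
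\[ \Emb(N,N') \to \Mor(\mu_N, \mu_{N'}), \]
which sends an embedding to a morphism whose bundle map is the derivative. It is compatible with restriction to the components of $N$.
\end{proposition}

\begin{proof}
Fix a bundle map $f \colon TN \to TN'$. Since $N \times N \simeq C_N \cup_{S(TN)} D(TN)$ and $D(TN) \simeq \Delta$, a homotopy of sections relative to $\Delta$ is the same as a homotopy over $C_N$ which is prescribed over $S(TN)$. Over $C_N$ the section $f_*\lambda_N$ is identified with $\infty$. So the morphisms covering $f$ are the equivariant lifts of $C_N \to N' \times N'$ to $\wh C_{N'}$ with prescribed values on $S(TN)$. The prescribed value at $v$ is the ray from $0$ to $\infty$ through $f(v)$, and this is the image of the direction of $f(v)$ under $C_{N'} \to \wh C_{N'}$.

We therefore have a map $\Iv(N,N') \to \Mor(\mu_N, \mu_{N'})$. Each of its homotopy fibres is a space of equivariant sections over $C_N$, relative to $S(TN)$, of a fibration whose fibres are $(2n{-}4)$-connected by Lemma~\ref{l:freud}. The map $C_N \to N \times N$ is $2$-connected, so every equivariant local coefficient system on $C_N$ is pulled back from $N \times N$. By excision, the equivariant cohomology of $(C_N, S(TN))$ with such coefficients is that of $(N \times N, \Delta)$, which vanishes above degree $2k$. Obstruction theory now shows that $\Iv(N,N') \to \Mor(\mu_N, \mu_{N'})$ is $(2n-2k-3)$-connected, and the result follows from Theorem~\ref{t:GKW}.
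\end{proof}

\subsection{Destabilising forms} \label{ss:destab}

The fibration $E_{\tau \oplus \R}$ is the fibrewise smash product of $E_\tau$ with $\R \cup \{\infty\}$, on which $\Z_2$ acts by negation. We define
\[ \st \colon \mcal Q^n(K) \to \mcal Q^{n+1}(K), \quad (\tau, \lambda) \mapsto (\tau \oplus \R, \lambda \wedge 0). \]
With the product tubular neighbourhood we have
\begin{equation} \label{eq:prod}
\lambda_{N \times \R}\bigl((x,a),(y,b)\bigr) = \lambda_N(x,y) \wedge (a-b),
\end{equation}
so $\st(\mu_N)$ is the form of $N \times \R$.

Let $\mu^+ = (\tau^+, \lambda^+) \in \mcal Q^{n+1}(K)$, and let $\mcal D(\mu^+)$ be the homotopy fibre of $\st$ over $\mu^+$. Let $\mcal N(\mu^+)$ be the space of paths from $\lambda^+$ to $\infty$ in the space of all sections of $E_{\tau^+}$. Here we impose no equivariance and no condition on the diagonal. The paths $t \mapsto \lambda \wedge t$, for $t \in [0,\infty]$, define a map
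\[ \nu \colon \mcal D(\mu^+) \to \mcal N(\mu^+). \]

\begin{lemma} \label{l:destab}
If $K$ has dimension at most $k \leq n-3$, then $\nu$ is a bijection on path components.
\end{lemma}

\begin{proof}
The space $\mcal D(\mu^+)$ fibres over the space of splittings $\tau^+ \cong \tau \oplus \R$. The space $\mcal N(\mu^+)$ fibres over the space of paths from $z$ to $\infty$ over $\Delta$. Each base is a space of sections over $K$ of a fibration with $(n{-}1)$-connected fibres, so each is simply connected. Since $\nu$ covers a map of the bases, it suffices to compare the fibres.

Fix a splitting. The corresponding fibre of $\mcal D(\mu^+)$ is the space of equivariant lifts of $\lambda^+$ along $E_\tau \to E_{\tau^+}$, relative to $\Delta$. Let $E' \to E_{\tau^+}$ be the fibration whose fibre over a point is the space of ordered pairs of fibrewise paths from that point to $\infty$. We let $\Z_2$ act on $E'$ by acting on the two paths and exchanging them. An equivariant lift to $E'$ is determined by its first path. So the fibre of $\mcal N(\mu^+)$ is the space of equivariant lifts of $\lambda^+$ to $E'$, relative to $\Delta$.

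The two paths $t \mapsto p \wedge (\pm t)$ define an equivariant map $E_\tau \to E'$ over $E_{\tau^+}$, and this induces $\nu$. Over $(x,y)$ it is the suspension map $E_\tau(x,y) \to \Omega\Sigma E_\tau(x,y)$, which is $(2n{-}1)$-connected. By Lemma~\ref{l:conn} the map of fibres is $(2n-1-2k)$-connected, and so is bijective on components.
\end{proof}

Now let $(W, \phi)$ be an $(n{+}1)$-thickening of $K$. We may assume that $\phi$ has image in the complement $W_0$ of an open collar of $\del W$. Suppose that $h$ is a homotopy from $\phi$ to a map into this collar. Then $(x,y) \mapsto (h_t(x), \phi(y))$ deforms $\phi \times \phi$ into $C_W$, where $\lambda_W$ is identified with $\infty$. Thus $h$ determines an element
\[ [h] \in \pi_0\mcal N(\phi^*\mu_W), \]
which is unchanged when $h$ is deformed through homotopies of the same kind.

\begin{lemma} \label{l:push}
If $k \geq 3$ and $2n \geq 3k+3$, then every element of $\pi_0\mcal N(\phi^*\mu_W)$ has the form $[h]$.
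\end{lemma}

\begin{proof}
Consider the following square, in which the vertical maps restrict to the two summands:
\[
\xymatrix{
\Emb(W_0 \sqcup W_0, W) \ar[r] \ar[d] & \Mor(\mu_{W_0 \sqcup W_0}, \mu_W) \ar[d] \\
\Emb(W_0, W)^2 \ar[r] & \Mor(\mu_{W_0}, \mu_W)^2.
}
\]
By (T1) and Proposition~\ref{p:emb}, applied in dimension $n+1$, the horizontal maps are $2$-connected. So the map between the vertical homotopy fibres, taken over two copies of the inclusion, is onto on components.

The two off-diagonal components of $(W_0 \sqcup W_0)^2$ are exchanged by $\Z_2$, and $\lambda_{W_0 \sqcup W_0} = \infty$ on them. Hence the right-hand fibre is $\mcal N(\phi^*\mu_W)$. By isotopy extension, every component of the left-hand fibre contains a point at which the second embedding is the inclusion, with its constant isotopy. Such a point is an isotopy $e_t$ from the inclusion of $W_0$ to an embedding into the collar. Its image in $\pi_0\mcal N(\phi^*\mu_W)$ is $[h]$ for $h_t = e_t \circ \phi$.
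\end{proof}

\subsection{The proof of Theorem~\ref{t:thick}} \label{ss:proof}

\begin{proof}[Proof of Theorem~\ref{t:thick}]
The hypotheses imply that $n \geq 6$ and $k \leq n-3$.

First we prove injectivity. Suppose that $(N,\phi)$ and $(N',\phi')$ have homotopic forms. Then there is a morphism $\mu_N \to \mu_{N'}$ whose underlying map is homotopic to $\phi'\phi^{-1}$. By (T1) and Proposition~\ref{p:emb}, this map is homotopic to an embedding $N \to \inte N'$. Both manifolds have spines of codimension at least three, so the region between them and both of its boundary components have fundamental group $\pi_1(K)$. The embedding is a simple homotopy equivalence, so by excision this region is an $s$-cobordism. The $s$-cobordism theorem shows that the thickenings are equivalent.

We prove surjectivity by downward induction on $n$. If $n \geq 2k+1$, then the space of forms with a given bundle is connected by Lemma~\ref{l:conn}, since the fibres of $E_\tau$ are $(n{-}1)$-connected. So the result follows from (T3).

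In general, let $\mu \in \mcal Q^n(K)$. By induction there are an $(n{+}1)$-thickening $(W,\phi)$ and a path from $\st(\mu)$ to $\phi^*\mu_W$. This makes $\mu$ a point of $\mcal D(\phi^*\mu_W)$. By Lemma~\ref{l:push} we have $\nu(\mu) = [h]$ for some $h$, and we may regard $h$ as a homotopy from $\phi$ to a map $g \colon K \to \del W$.

The inclusion $\del W \to W$ is $(n{-}k)$-connected by (T1), so $g$ is $(n{-}k{-}1)$-connected. As $n-k-1 \geq 2k-n+1$, we may apply (T2). After deforming $h$, we may therefore assume that $g$ is a simple homotopy equivalence onto an $n$-thickening $N \subset \del W$. The inclusion $N \to W$ is a simple homotopy equivalence, and removing $N$ from $\del W$ does not change the fundamental group. By duality and the relative $s$-cobordism theorem, $W \cong N \times [-1,1]$ with $N$ corresponding to $N \times \{1\}$.

The space of homotopies in $W$ which end at $g$ is contractible. So we can deform the pair $(\phi, h)$, keeping $g$ fixed, to the map $(g,0) \colon K \to N \times \{0\}$ and the vertical homotopy $t \mapsto (g,t)$. By \eqref{eq:prod}, this deformation gives a path from $\st(g^*\mu_N)$ to $\phi^*\mu_W$, and so makes $g^*\mu_N$ a point of $\mcal D(\phi^*\mu_W)$. Also by \eqref{eq:prod}, the vertical homotopy induces the path $t \mapsto g^*\lambda_N \wedge t$. Therefore
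\[ \nu(g^*\mu_N) = [h] = \nu(\mu). \]
By Lemma~\ref{l:destab}, the forms $g^*\mu_N$ and $\mu$ are homotopic.

In the oriented case the morphism in the first part preserves orientations, and hence so does the embedding. In the second part we orient $N$ using the isomorphism $g^*TN \cong \tau$.
\end{proof}

\section{Forms on highly connected complexes} \label{s:hc}

In this section we replace $E_\tau$ by the fixed space $\Thom(B)$ and deduce Theorem~\ref{t:hc}. Let $\mcal Q^n_r(K)$ be the space of pairs consisting of a map $K \to B$ and an equivariant extension $K \times K \to \Thom(B)$. It is contravariant in $K$, and its set of components is $Q^n_r(K)$.

\begin{lemma} \label{l:thom}
Let $K$ be $r$-connected of dimension at most $k$, where $r \geq 1$ and $2k < n+r$. Then homotopy classes of oriented $n$-dimensional forms on $K$ are in bijection with $Q^n_r(K)$.
\end{lemma}

\begin{proof}
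The fibre of $B \to BSO(n)$ is connected and has no homotopy above degree $r-1$. Since $K$ is $r$-connected, the space of lifts to $B$ of any map $K \to BSO(n)$ is nonempty and connected. So equipping forms with such lifts does not change the set of components.

Given a lift, evaluation at the midpoint maps the space of paths from $x$ to $y$ to $B$. This map has $(r{-}1)$-connected source and $r$-connected target, so it is $r$-connected. It induces an $(n{+}r)$-connected map $E_\tau(x,y) \to \Thom(B)$. These maps are equivariant and take $z$ to the zero section. By Lemma~\ref{l:conn}, the resulting map to $\mcal Q^n_r(K)$ is $(n+r-2k)$-connected on each fibre over $\Map(K,B)$.
\end{proof}

For a manifold $N$, the resulting element of $Q^n_r(N)$ is the usual collapse map $N \times N \to \Thom(TN) \to \Thom(B)$. In particular, it is natural for oriented codimension zero embeddings of $r$-connected manifolds.

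\begin{proof}[Proof of Theorem~\ref{t:hc}]
Set $k = n-r-1$. The inequalities $2r+2 \leq n \leq 3r$ give $k \geq 3$, $2n \geq 3k+3$ and $2k < n+r$. By Theorem~\ref{t:thick} and Lemma~\ref{l:thom}, oriented $n$-thickenings of an $r$-connected complex $K$ of dimension at most $k$ are in bijection with $Q^n_r(K)$.

If $N$ is almost closed and $r$-connected, then $H^i(N) = 0$ for $i > k$ by duality. So $N$ is a thickening of such a complex, and all homotopy equivalences in question are simple. Conversely, let $N$ be any oriented thickening of $K$. The collapse map pulls the Thom class back to the diagonal class, and up to sign the slant product with this class is
\[ H_i(N) \to H_i(N, \del N) \cong H^{n-i}(N). \]
This is an isomorphism for $0 < i < n$ if and only if $\del N$ is a homology sphere. Since $\del N$ is simply connected, the form is nonsingular if and only if $N$ is almost closed. Dividing by homotopy equivalences of $K$ completes the proof.
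\end{proof}

\begin{example} \label{ex:wedge}
Let $K$ be a wedge of copies $K_i$ of $S^k$, with $3 \leq k \leq n-3$ and $r = k-1$. Restriction gives a bijection
\[ Q^n_r(K) \cong \prod_i Q^n_r(K_i) \times \prod_{i<j} [K_i \times K_j, \Thom(B)]. \]
Indeed, after fixing forms on the $K_i$, it remains to extend a map over each product $K_i \times K_j$ with $i<j$, and the space of maps $K_i \vee K_j \to \Thom(B)$ is simply connected. When $n = 2k$, the factors in the second product are copies of $\Z$ and record intersection numbers. Those in the first product classify oriented thickenings of $S^k$, and so are copies of $\pi_{k-1}(SO_k)$. This recovers the forms of \cite{Wa1} and \cite{C-N}.
\end{example}

\begin{remark} \label{r:sharp}
Let $k = 2j$ and $n = 3j+1$ with $j \geq 2$, so that $2n = 3k+2$. Attach three $k$-handles to $D^n$ along the Borromean link of $(2j{-}1)$-spheres in $S^{3j}$, with its standard framing. Every two-component sublink is trivial. By Example~\ref{ex:wedge}, this thickening has the same form as the one obtained from the trivial link. The two are not diffeomorphic, because the triple linking number gives a nonzero triple cup product on $H^j$ of the boundary of the first, while the second has boundary $\sharp_3 (S^{2j} \times S^j)$.
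\end{remark}

\section{Splitting off the tangent bundle} \label{s:split}

In this section we assume \eqref{eq:range} and prove Theorem~\ref{t:split}. We set
\[ k := n-r-1, \qquad e := 2k-n = n-2r-2 \qquad \text{and} \qquad R := \tau_{\leq e}\Sph, \]
the last being a Postnikov truncation of the sphere spectrum. Note that $0 \leq e < r$ and $k \leq 2r-13$.

\subsection{Two estimates on Adams filtration} \label{ss:adams}

Let $I$ be the fibre of $\Sph \to H\F_2$, and write $I^s$ for its $s$-fold smash power. It is connective. A map to a spectrum $X$ has {\em Adams filtration at least $s$} if it lifts to $I^s \wedge X$. We write $BO\an{m}$ for the $(m{-}1)$-connected cover of $BO$, and use two classical results.

\begin{enumerate}
\item[(S)] Let $m > 0$ be congruent to $0, 1, 2$ or $4$ mod $8$. Then the map $BO\an{m} \to K(\pi_mBO, m)$ is onto in mod $2$ cohomology in degrees less than $2^{\varphi(m)}$ \cite[Theorem A]{St}. Consequently $BO\an{m+1} \to BO\an{m}$ is zero on reduced mod $2$ homology in these degrees.
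\item[(A)] Let $X$ be a spectrum of finite type with cells in dimensions at least $\ell$, whose mod $2$ cohomology is free over the exterior algebra on $Sq^1$. Then the mod $2$ Adams spectral sequence of $X$ has $E_2^{s,t} = 0$ for $t-s < \ell + 2s - 3$ \cite[Theorem 2.1]{A2}.
\end{enumerate}

Set $s := \varphi(r-8) - \lfloor \log_2 n \rfloor$. Since $2\varphi(m) \geq m-1$ for all $m$, the inequality \eqref{eq:range} gives
\begin{equation} \label{eq:s}
2s \geq r - 9 - 2\log_2 n \geq e+5.
\end{equation}

\begin{lemma} \label{l:stong}
Let $Z$ be a finite $(r{-}8)$-connected complex of dimension at most $n$. The suspension spectrum of any based map $Z \to BO$ has Adams filtration at least $s$.
\end{lemma}

\begin{proof}
The map lifts to $BO\an{r-7}$. Among the maps $BO\an{m+1} \to BO\an{m}$ with $m \leq r-8$, there are $s$ to which (S) applies with $2^{\varphi(m)} > n$. Consider one of them, and suppose that we are given a map $\Sigma^\infty Z \to I^j \wedge BO\an{m+1}$. By the K\"unneth theorem, its composite to $I^j \wedge BO\an{m}$ is zero on mod $2$ homology. Hence the further composite to $H\F_2 \wedge I^j \wedge BO\an{m}$ is null, and the map lifts to $I^{j+1} \wedge BO\an{m}$. Descending the tower proves the lemma.
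\end{proof}

\begin{lemma} \label{l:vanish}
For $X = \Sigma^\infty\RP^\infty$, the composition $I^s \wedge X \to X \to R \wedge X$ is null.
\end{lemma}

\begin{proof}
Let $F$ be the fibre of $\Sph \to H\Z$. It is of finite type with cells in dimensions at least $1$, and its homotopy groups are finite. Its mod $2$ cohomology is free over the exterior algebra on $Sq^1$, because the $Sq^1$-homology of $H^*(H\Z; \F_2)$ is concentrated in degree $0$.

The spectrum $H\Z \wedge X$ is a sum of shifts of $H\F_2$, and $I \wedge X \to X$ is zero on mod $2$ cohomology. So $I \wedge X \to X$ lifts to $F \wedge X$. The map in the lemma therefore factors through the smash product of $X$ with
\[ \alpha \colon I^{s-1} \wedge F \to F \to \Sph \to R. \]
Odd integers act invertibly on $X$, so it suffices to show that $\alpha$ has odd order.

As $R$ has no homotopy above degree $e$, we may check this on a finite $e$-skeleton $L$ of $I^{s-1} \wedge F$. The map $L \to F$ is an element of the finite group $\pi_0(DL \wedge F)$ with Adams filtration at least $s-1$. We apply (A) to $DL \wedge F$ with $\ell = 1-e$. By \eqref{eq:s} we have $(1-e) + 2(s-1) - 3 > 0$, so the $E_2$-term vanishes in stem $0$ in all filtrations at least $s-1$. Hence the element has odd order.
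\end{proof}

\subsection{An equivariant Thom class} \label{ss:thomclass}

Let $Z$ be a finite $(r{-}8)$-connected complex of dimension at most $k-7$ with a $(k{-}7)$-connected map to $\Omega^8B$, and set $b := \Sigma^8Z$. The evaluation map $\Sigma^8\Omega^8B \to B$ is $(2r{-}6)$-connected. So $b$ is an $r$-connected complex with a $(k{+}1)$-connected map to $B$. Let $\Thom(b)$ be the Thom space of the induced bundle.

Write $S^{n\sigma}$ for the one-point compactification of $\R^n$, with $\Z_2$ acting by negation. Let
\[ u \colon S^{n\sigma} \to A := \Omega^\infty(R \wedge S^{n\sigma}) \]
be the unit map, and let $a := u(0)$.

\begin{proposition} \label{p:U}
There is a based equivariant map $U \colon \Thom(b) \to A$ which restricts to $u$ over the base point of $b$, and to the constant map with value $a$ on the zero section.
\end{proposition}

\begin{proof}
For an $n$-dimensional inner product space $V$, let $\mcal U(V)$ be the space of based equivariant maps $V \cup \{\infty\} \to A$ which send $0$ to $a$. We need a section of the associated bundle over $b$, with value $u$ at the base point. Let $c \colon \Sigma^7Z \to O(n)$ be the clutching function. The section exists if the based map $\Sigma^7Z \to \mcal U(\R^n)$ given by $x \mapsto u \circ c(x)$ is null-homotopic.

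Consider the spectrum
\[ P := \map(S^{n\sigma}/S^0, S^{n\sigma})^{h\Z_2}. \]
Since $S^{n\sigma}/S^0$ is the suspension of $S^{n-1}_+$ with the antipodal action, $P$ is the spectrum of sections over $\RP^{n-1}$ of the spherical fibration of its stable tangent bundle. By Atiyah duality,
\[ P \simeq \Sigma^\infty\RP^{n-1}_+ \simeq \Sph \vee \Sigma^\infty\RP^{n-1}. \]
Subtracting $u$ identifies $\mcal U(\R^n)$ with $\Omega^\infty(R \wedge P)$. Every $g \in O(n)$ acts equivariantly on $S^{n\sigma}$ and fixes $S^0$, so $g \mapsto g-1$ defines a based map $\kappa \colon O(n) \to \Omega^\infty P$. Our obstruction is the image in $R \wedge P$ of the map
\[ j \colon \Sigma^\infty\Sigma^7Z \to P \]
adjoint to $\kappa \circ c$.

The map $j$ factors through the sevenfold suspension of $\Sigma^\infty Z \to \Sigma^\infty\Omega^7_0O(n)$, where the subscript denotes the base point component. By Bott periodicity there is an $(n{-}8)$-connected map $\Omega^7_0O(n) \to BO$, and it remains $(n{-}8)$-connected after smashing with $I^s$. As $\dim Z < n-8$, Lemma~\ref{l:stong} implies that $\Sigma^\infty Z \to \Sigma^\infty\Omega^7_0O(n)$ has Adams filtration at least $s$. Hence so does $j$.

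It remains to consider the two summands of $R \wedge P$. The component of the obstruction in $R$ vanishes, because $\Sigma^7Z$ is $(r{-}1)$-connected and $e < r$. The component in $R \wedge \RP^{n-1}$ becomes null in $R \wedge \RP^\infty$ by Lemma~\ref{l:vanish}. It was therefore already null, since $\Sigma^7Z$ has dimension at most $k < n-1$.
\end{proof}

We fix one such map $U$. The bijections of Theorem~\ref{t:split} may depend on this choice.

\subsection{The proof of Theorem~\ref{t:split}} \label{ss:splitproof}

\begin{proof}[Proof of Theorem~\ref{t:split}]
a) Define $\mcal Q_b(K)$ in the same way as $\mcal Q^n_r(K)$, using $(\Thom(b), b)$ in place of $(\Thom(B), B)$. The map $\Map(K,b) \to \Map(K,B)$ is $1$-connected, and $\Thom(b) \to \Thom(B)$ is $(n{+}k{+}1)$-connected. By Lemma~\ref{l:conn}, $\mcal Q_b(K) \to \mcal Q^n_r(K)$ is $1$-connected. Moreover $[K,b] = [K,B] = \wt{KO}(K)$.

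For $\lambda \in \mcal Q_b(K)$, the map $U \circ \lambda - a$ vanishes on $\Delta$. So we obtain a natural map
\begin{equation} \label{eq:splitmap}
\mcal Q_b(K) \to \Map(K,b) \times \Omega^\infty \map\bigl((K \times K)/\Delta, R \wedge S^{n\sigma}\bigr)^{h\Z_2}.
\end{equation}
The inclusion $S^n \to \Thom(b)$ is $(n{+}r)$-connected, and $e < r$. Hence $U$ is an isomorphism on homotopy groups up to degree $n+e = 2k$, above which those of $A$ vanish. So $U$ is $(2k{+}1)$-connected, and Lemma~\ref{l:conn} shows that \eqref{eq:splitmap} is $1$-connected on each fibre over $\Map(K,b)$. It is therefore bijective on components.

The components of the second factor are given by the natural isomorphisms
\begin{align*}
\pi_0 \map\bigl((K \times K)/\Delta, R \wedge S^{n\sigma}\bigr)^{h\Z_2}
& \cong \pi_0 \map\bigl((K \times K)/\Delta, S^{n\sigma}\bigr)^{h\Z_2} \\
& \cong \pi_0 \map\bigl((K \times K)/\Delta, S^{n\sigma}\bigr)_{h\Z_2} \\
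& \cong \pi_0 \map\bigl(K \wedge K, S^{n\sigma}\bigr)_{h\Z_2} \\
& \cong \pi_n(D_2K^*).
\end{align*}
The first holds because the stable map $S^n \to R \wedge S^n$ is $(2k{+}1)$-connected. The second is the norm isomorphism for a finite free complex. The third holds because $\Delta$ and $K \vee K$ have dimension at most $n-2$, so that both sides agree with $\pi_0\map((K \times K)_+, S^{n\sigma})_{h\Z_2}$. The last comes from the equivariant identification of $S^n \wedge S^n$ with $\Sigma^nS^{n\sigma}$. This proves a).

b) Let $\psi \in \pi_n(D_2K^*)$ be the class associated to $\lambda$. Under the isomorphisms above, forgetting equivariance corresponds to the transfer. So
\begin{equation} \label{eq:tr}
\tr(\psi) = \lambda^*U \quad \text{in} \quad \pi_n(K^* \wedge K^*) \cong \wt R^n(K \wedge K) \subseteq R^n(K \times K).
\end{equation}
The image of $U$ in integral cohomology is the Thom class. Hence $\lambda$ is nonsingular if and only if the adjoint $\Sigma^\infty K \to K^*$ of $\tr(\psi)$ is a homology isomorphism, that is, an equivalence. In this case $K^*$ is $r$-connected. As $\wt{KO}(K) = KO_n(K^*)$, we obtain an $(n,r)$-triple.

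Conversely, let $(Y, \psi, \xi)$ be an $(n,r)$-triple. Then $\Sigma^nDY \simeq Y$ is $r$-connected and has a cell structure of dimension at most $k$. Since $k \leq 2r$, the Freudenthal theorem shows that such a spectrum is $\Sigma^\infty K$ for an $r$-connected complex $K$ of dimension at most $k$. It also shows that stable and unstable homotopy equivalences between these complexes agree. The bijection in b) now follows from a) and Theorem~\ref{t:hc}.

Finally, let $N = N_1 \natural N_2$. Its spectrum is $Y_1 \vee Y_2$, and
\[ \pi_n D_2(Y_1 \vee Y_2) = \pi_n(D_2Y_1) \oplus \pi_n(D_2Y_2) \oplus \pi_n(Y_1 \wedge Y_2). \]
By naturality, the first two components of $\psi$ are the classes of $N_1$ and $N_2$, and likewise for $\xi$. By \eqref{eq:tr}, the third component is detected by the restriction of $\lambda_N^*U$ to $N_1 \times N_2$. This vanishes because $N_1$ and $N_2$ embed disjointly in $N$. So the bijection is additive.
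\end{proof}

\begin{example}
If $Y$ is a wedge of spheres $S^{a_i}$, then
\[ \pi_n(D_2Y) \cong \bigoplus_i \pi^s_{n-a_i}\bigl(\RP^\infty/\RP^{a_i-1}\bigr) \oplus \bigoplus_{i<j} \pi^s_{n-a_i-a_j}. \]
When every $a_i$ equals $q = n/2$, this is the group of $(-1)^q$-quadratic forms on $H^q(Y)$, and $\xi$ is a homomorphism $H^q(Y) \to \pi_q(BO)$. A triple is then a nonsingular form over the split form parameter $Q_\pm \oplus \pi_q(BO)$ of \cite{C-N}.
\end{example}

\section{Periodicity and closed manifolds} \label{s:app}

In this section we deduce the remaining two results of the Introduction from Theorem~\ref{t:split}.

\subsection{Periodicity}

We combine Bott periodicity for $\xi$ with James periodicity for $\psi$.

\begin{proof}[Proof of Theorem~\ref{t:period}]
Since $2\log_2(1 + 2d/n) \leq d$, the pair $(n+2d, r+d)$ also satisfies \eqref{eq:range}. By Theorem~\ref{t:split}, it suffices to extend $Y \mapsto \Sigma^dY$ to an additive bijection on isomorphism classes of triples.

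As $8$ divides $d$, there is a natural isomorphism $KO_n(Y) \cong KO_{n+2d}(\Sigma^dY)$. For the quadratic class we have
\[ \pi_{n+2d}(D_2\Sigma^dY) \cong \pi_n\bigl((\Sigma^{-d}S^{d\sigma} \wedge Y \wedge Y)_{h\Z_2}\bigr). \]
Both the spectrum on the right and $D_2Y$ are homotopy colimits over $\RP^\infty$ of families of $(2r{+}1)$-connected spectra. So their $n$th homotopy groups are unchanged when we restrict the families to $\RP^{n-2r-1}$.

Over $\RP^{n-2r-1}$, the sum of $d$ copies of the canonical line bundle is stably trivial, because $2^{\varphi(n-2r-1)}$ divides $d$ \cite[Theorem 7.4]{A1}. A choice of stable trivialisation identifies the two families, naturally in $Y$. This gives a natural isomorphism
\[ \pi_n(D_2Y) \cong \pi_{n+2d}(D_2\Sigma^dY). \]
On the double cover, the trivialisation differs from the tautological one by a family of equivalences of spheres. So the isomorphism preserves the homology class of the transfer up to sign, and hence preserves nonsingularity.

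By naturality, the resulting bijection on triples respects isomorphisms and sums. If it sends $N$ to $N'$, then $N'$ is stably equivalent to $\Sigma^dN$. Both are in the Freudenthal range, so they are homotopy equivalent.
\end{proof}

\subsection{Closed manifolds}

Let $bP_{m+1} \subseteq \Theta_m$ be the subgroup of homotopy spheres which bound parallelisable manifolds. It is trivial when $m$ is even \cite{K-M}. We use the following result.

\begin{theorem}[Burklund--Hahn--Senger \cite{B-H-S2}] \label{t:BHS}
Fix $c > 5/12$ and let $m$ be sufficiently large. If $M$ is a closed oriented $\lfloor cm \rfloor$-connected $m$-manifold and $\Sigma \in \Theta_m$ satisfies $M \sharp \Sigma \cong M$, then $\Sigma \in bP_{m+1}$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{c:closed}]
For large $n$ the inequality \eqref{eq:range} holds, so triples correspond to elements $N \in \mcal M^n_r$. The closed manifolds with punctured manifold $N$ form one orbit of $\Theta_n$ if $\del N$ is the standard sphere, and there are none otherwise. If $n$ is even, then these orbits are free by Theorem~\ref{t:BHS}. This proves b).

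For a), let $n = 2q+1$. We must show that $\Sigma = \del N$ is standard. The manifold $N$ is a null-bordism of $\Sigma$ over $BO\an{r+1}$. By surgery below the middle dimension, there is a closed $2q$-manifold $M$ with a $q$-connected normal map to $BO\an{r+1}$. It is $r$-connected because $r \leq q-1$. Now $M$ and $M \sharp \Sigma$ are bordant normal $(q{-}1)$-smoothings with the same Euler characteristic. By Kreck's theorem \cite[Corollary 3]{Kr}, they become orientation-preservingly diffeomorphic after adding the same number of copies of $S^q \times S^q$. So $M' \sharp \Sigma \cong M'$ for an $r$-connected manifold $M'$, and Theorem~\ref{t:BHS} gives $\Sigma \in bP_{2q+1} = 0$.
\end{proof}

\end{document}
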